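# Anderson localization with singular disorder on graphs of bounded degree

Claude

*Autonomous unpublished manuscript*

We prove exponential dynamical localization, at large disorder and at extreme energies, for the Anderson model on an arbitrary graph of bounded degree. The single-site laws may be singular or purely atomic, provided that no atom has mass above a threshold depending on the degree. No assumption is made on moments, volume growth or unique continuation. Applications include all non-atomic laws and the discrete model studied by Imbrie on $\mathbb Z^d$.

## 1. Introduction

There are two classical approaches to Anderson localization beyond one dimension. The fractional moment method of Aizenman and Molchanov [1] works on every graph of bounded degree (see [2, 20]), but it needs a regular single-site law, typically a Hölder continuous one. The multiscale analysis of Fröhlich and Spencer [9] tolerates more singular laws [4, 8], but it relies on slow volume growth (see the discussion in [19]).

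The known results for laws with atoms depend strongly on geometry. The line was treated by Carmona, Klein and Martinelli [4], and radially symmetric disorder on trees by Damanik, Fillman and Sukhtaiev [5]. Following the continuum work of Bourgain and Kenig [3], localization near the spectral edge for Bernoulli potentials was obtained on $\mathbb Z^2$ by Ding and Smart [7], on $\mathbb Z^3$ by Li and Zhang [15], and on every $\mathbb Z^d$ by Li, Liu and Zhang [14]. See also Li [13] for large disorder on $\mathbb Z^2$. These multidimensional results rest on unique continuation.

The closest earlier work is that of Imbrie [11]. He proved localization at all energies on $\mathbb Z^d$ for a potential uniformly distributed on $N\gg1$ points and hopping at most $(N-1)^{-20}$, with power-law decay of the mean eigenfunction correlator. His proof uses an exponential bound on how fast eigenfunctions can vary, and he notes that it does not apply to the kagome lattice. Here we remove the regularity assumption and the geometric assumptions together.

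Consider a connected graph, finite or infinite, with vertex set $\mathbb V$ and all degrees at most $\Delta\ge2$. Write $x\sim y$ for neighbours, $d(x,y)$ for the graph distance and $B(x,r)$ for the closed ball. A *hopping matrix* is a Hermitian matrix $A$ with $|A(x,y)|\le1$, and $A(x,y)=0$ unless $x\sim y$. Let $V_x$, $x\in\mathbb V$, be independent real random variables, and let
$$H=A+V\qquad\text{on }\ell^2(\mathbb V).$$
For $I\subseteq\mathbb R$, the eigenfunction correlator is
$$Q_I(x,y)=\sup\{|\langle\delta_x,f(H)\delta_y\rangle|:\ f\text{ Borel},\ |f|\le \mathbf 1_I\}.$$
We ask the following, assuming no continuity of the laws of the $V_x$.

***Question 1.*** *Does $\mathbb E\,Q_I(x,y)$ decay exponentially at large disorder and at extreme energies?*

***Question 2.*** *Is the spectrum a.s. pure point in these regimes?*

Both answers are positive when the atoms are small. To our knowledge, this was not known on general graphs even for non-atomic laws. The theorems are stated in Section 2. Section 3 contains the estimates at a fixed energy, Section 4 deduces the theorems from them, and Section 5 gives applications.

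## 2. Main results

Let $I$ be an open interval, possibly unbounded, and let $\kappa\in(0,1]$. Our conditions are
$$
\begin{aligned}
\mathbb P(|V_x-t|\le\kappa)&\le\varepsilon &&\forall x\in\mathbb V,\ t\in\mathbb R,\\
\mathbb P(|V_x-E|<M/\kappa)&\le\varepsilon &&\forall x\in\mathbb V,\ E\in I.
\end{aligned}\tag{2.1}
$$
They place no restriction on the laws at scales below $\kappa$.

**Theorem 1.** *For every $\Delta\ge2$ and $a>0$ there are $\varepsilon>0$ and $M,C<\infty$, depending only on $\Delta$ and $a$, such that (2.1) implies*
$$\mathbb E\,Q_I(x,y)\le Ce^{-a\,d(x,y)}\qquad\forall x,y\in\mathbb V.$$

**Theorem 2.** *Let $b>0$, and suppose that (2.1) holds with the constants given by Theorem 1 for $a=b+1+\log\Delta$.*

(a) $\displaystyle\sup_x\,\mathbb E\sum_y e^{b\,d(x,y)}\sup_{t\in\mathbb R}|\langle\delta_y,e^{-itH}\mathbf 1_I(H)\delta_x\rangle|<\infty.$

(b) *Almost surely, the range of $\mathbf 1_I(H)$ has an orthonormal basis of eigenfunctions, each of which is $O(e^{-b\,d(x,\cdot)})$ for any fixed $x$.*

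The value of $\varepsilon$ that we obtain is very small. In particular, two-point laws are not covered.

Under (2.1), the usual a priori estimates can be false. Suppose that $A$ is the adjacency matrix, that $x$ and $x'$ have the same neighbours, and that $V_x=V_{x'}=t$ with positive probability. On this event $\delta_x-\delta_{x'}$ is an eigenfunction. Hence the mean spectral measure has an atom at $t$, and every fractional moment of $(H-t-i\eta)^{-1}(x,x)$ diverges as $\eta\downarrow0$.

For this reason, we control resolvents only on the boundaries of the cells of a random partition. Cells are grown around resonant sites until their boundaries respond weakly to sources. If a cell still responds strongly, some solution increases geometrically along a path into it, and the potential must be tuned at many sites of that path. These sites pay for the growth of the cells.

## 3. Fixed-energy results

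In this section the graph is finite, $E\in I$ is fixed, and $z=E+i\eta$ with $\eta>0$. Put
$$\tau=\frac{\Delta\kappa}{M},\qquad q=3\Delta^9\varepsilon^{1/16},\qquad c=\frac1{4\cdot10^6},\qquad\theta=\Delta^22^{\Delta+1}q^{c}.$$
We assume that $M\ge25\Delta^{37}$ and that $\varepsilon$ is so small that $\theta\le1/2$. Then $\varepsilon\le q\le 1/2$ and
$$\tau\le\frac{\kappa}{25\Delta^{36}}.\tag{3.1}$$

For $D\subseteq\mathbb V$, let $H_D$ and $A_D$ be the restrictions to $\ell^2(D)$. Let $e_D(v)$ be the number of neighbours of $v$ outside $D$, and let $\partial D=\{v\in D:e_D(v)>0\}$. We call $D$ *quiet* for $H$ if, for every $\eta>0$ and every $f:D\to\mathbb C$,
$$|f|\le e_D\ \text{ on }D\quad\Longrightarrow\quad|(H_D-z)^{-1}f|\le\tau\ \text{ on }\partial D.\tag{3.2}$$
The set $\mathbb V$ is quiet, and so is $\{v\}$ whenever $|V_v-E|\ge M/\kappa$.

Two cells of a partition of $\mathbb V$ are adjacent if an edge joins them. Paths of cells and distances between cells refer to this adjacency. We write $G=(H-z)^{-1}$, and $\mu_w$ for the spectral measure of $\delta_w$.

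**Lemma 1.** *Suppose that $\mathbb V$ is partitioned into quiet cells, and let $w$ be a boundary vertex of a cell. Then, for all $\eta>0$,*

(a) $|G(w,w)|\le1$ *and* $\mu_w([E-\eta,E+\eta])\le2\eta$;

(b) $|G(w,y)|\le\tau^\rho\eta^{-1/2}$ *if the cells of $w$ and $y$ are at distance at least $\rho$.*

**Proof.** (a) Let $u=G\delta_w$, and let $m$ be the maximum of $|u|$ over all boundary vertices of cells. On each cell $D$ we have $|(H_D-z)u|\le(m+1)e_D$. Hence $m\le\tau(m+1)$, so $m\le1$. The second claim follows from $\operatorname{Im}G(w,w)\ge\mu_w([E-\eta,E+\eta])/(2\eta)$.

(b) Let $m_i$ be the maximum of $|G(\cdot,y)|$ over the boundaries of the cells at distance at least $i$ from the cell of $y$. Since $\eta\sum_v|G(w,v)|^2=\operatorname{Im}G(w,w)$, part (a) gives $m_0\le\eta^{-1/2}$. By (3.2), $m_i\le\tau m_{i-1}$ for $i\ge1$. $\square$

The next lemma replaces the Wegner estimate.

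**Lemma 2.** *Let $w_1,\dots,w_k$ be distinct vertices of $D\setminus\partial D$. Suppose that the $V_{w_j}$ are independent with $\sup_t\mathbb P(|V_{w_j}-t|\le\kappa)\le p\le1$, and that the rest of the potential is fixed. Let $\mathcal G$ be the event that there are $\eta>0$ and $u:D\to\mathbb C$ such that $f=(H_D-z)u$ is supported on $\partial D$ and, for $j=1,\dots,k$,*
$$\sum_{w\in\partial D}\bigl(|f(w)|+|u(w)|\bigr)+\sum_{l>j}\bigl(2|A_Du(w_l)|+|u(w_l)|\bigr)<\frac\kappa3\,|u(w_j)|.\tag{3.3}$$
*Then $\mathbb P(\mathcal G)\le|D|\,(15\sqrt p)^k$.*

**Remark 1.** The use of one influential site per scale is due to Imbrie [11]. The equivalence between Cauchy disorder and an imaginary potential, used below, goes back to Lloyd [16]. The last step of the proof is the first-moment bound for products of labels along a tree, as in [17, 18]. It lets us treat all $\eta>0$ at once, which is essential in Section 4.

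**Proof of Lemma 2.** Let $\xi=(\xi_w)$ be parameters in the closed lower half-plane. Define $H_j(\xi)$ from $H_D$ by replacing $V_w$ with $V_w+\xi_w$ for $w\in\partial D$, and with $E+\xi_w$ for $w\in\{w_{j+1},\dots,w_k\}$. Let $Y_j$ be the set of modified vertices. Let $K_j(\xi)$ be $H_j(\xi)$ with the row and column of $w_j$ deleted. The Schur complement formula gives
$$(H_j(\xi)-z)^{-1}(w_j,w_j)=\frac1{V_{w_j}-\Sigma_j},\qquad\Sigma_j=z+\langle\alpha_j,(K_j(\xi)-z)^{-1}\alpha_j\rangle,$$
where $\alpha_j=A_D\delta_{w_j}$. Note that $\operatorname{Im}\Sigma_j>0$, and that $K_j(\xi)$ does not depend on $V_{w_j},\dots,V_{w_k}$.

*Imaginary $\xi$.* Fix a potential in $\mathcal G$, together with $\eta$ and $u$. Take $\xi\equiv-i$ and write $R=(H_j(\xi)-z)^{-1}$. The function $g=(H_j(\xi)-z)u$ is supported on $Y_j$. It equals $f-iu$ on $\partial D$, and $A_Du-i(1+\eta)u$ at $w_l$ for $l>j$. Moreover,
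$$\eta|u(w_l)|\le|(V_{w_l}-z)u(w_l)|=|A_Du(w_l)|.$$
So (3.3) gives $\|g\|_2<\kappa|u(w_j)|/3$.

From $R-R^*=2iR(\eta+\mathbf 1_{Y_j})R^*$ we get $\sum_{v\in Y_j}|R(w_j,v)|^2\le\operatorname{Im}R(w_j,w_j)$. Since $u=Rg$, the Cauchy–Schwarz inequality yields $|R(w_j,w_j)|\ge9/\kappa^2$. Thus $X_j(\xi):=(\Sigma_j-V_{w_j})/\kappa$ satisfies $|X_j|\le1/9$ at $\xi\equiv-i$.

*Real $\xi$.* Now let the $\xi_w$ be independent standard Cauchy variables. The function $X_j/(X_j+i)$ is bounded and holomorphic in each $\xi_w$ on the lower half-plane, and continuous up to the real axis. By the Poisson formula, its mean equals its value at $\xi\equiv-i$, which has modulus at most $1/9$. For $\operatorname{Im}X\ge0$, the quantity
$$\operatorname{Re}\frac X{X+i}=\frac{|X|^2+\operatorname{Im}X}{|X|^2+2\operatorname{Im}X+1}$$
is non-negative, and it is at least $1/2$ when $|X|\ge1$. Hence $\mathbb P_\xi(|X_j|\ge1)\le1/4$. By Markov's inequality, with $\xi$-probability at least $1/2$,
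$$|V_{w_j}-\Sigma_j|\le\kappa\quad\text{for at least }k/2\text{ indices }j.\tag{3.4}$$
By Fubini's theorem, it is enough to show, for each fixed real $\xi$, that (3.4) holds for some $\eta>0$ with probability at most $\frac12|D|(15\sqrt p)^k$.

*A tree of intervals.* Fix a real $\xi$, and write the eigenvalues of $K_j(\xi)$ as $E+t_m$. Then $\Sigma_j=z+\sum_mc_m/(t_m-i\eta)$ with $c_m\ge0$. Put
$$h_j(\eta)=E+\sum_{m:\,|t_m|\ge\eta}\frac{c_m}{t_m}.$$
Comparing term by term,
$$|\operatorname{Re}\Sigma_j-h_j(\eta)|\le\sum_m\frac{c_m\eta}{t_m^2+\eta^2}\le\operatorname{Im}\Sigma_j.$$
So $|V_{w_j}-\Sigma_j|\le\kappa$ implies $|V_{w_j}-h_j(\eta)|\le2\kappa$.

Let $\Pi_j$ be the partition of $(0,\infty)$ into left-open intervals obtained by cutting at the numbers $|t_m|$ of all of $K_1,\dots,K_j$. The functions $h_1,\dots,h_j$ are constant on each interval of $\Pi_j$. Both they and $\Pi_j$ are determined by $V_{w_1},\dots,V_{w_{j-1}}$. Also, $|\Pi_1|\le|D|$.

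The matrices $K_j$ and $K_{j+1}$ share a principal submatrix of codimension one. By interlacing, an open interval containing no eigenvalue of $K_j$ contains at most two eigenvalues of $K_{j+1}$. Applying this on both sides of $E$, we see that each interval of $\Pi_j$ splits into at most five intervals of $\Pi_{j+1}$.

For $J\in\Pi_j$, let $N_j(J)$ be the number of $l\le j$ with $|V_{w_l}-h_l|\le2\kappa$ on $J$, and put $Z_j=\sum_{J\in\Pi_j}p^{-N_j(J)}$. A closed interval of length $4\kappa$ has probability at most $2p$. Hence $\mathbb EZ_1\le3|D|$ and
$$\mathbb E(Z_{j+1}\mid V_{w_1},\dots,V_{w_j})\le15Z_j.$$
If (3.4) holds for some $\eta$, then $Z_k\ge p^{-k/2}$. This has probability at most $\frac15|D|(15\sqrt p)^k$. $\square$

We now construct the partition. Fix an integer $\rho\ge100$, put $r=16\rho$, and fix vertices $o,y$ with $d(o,y)\ge7000r$. Until the end of the section, *the potential on $B=B(o,r)$ is fixed arbitrarily*, and (2.1) is assumed only outside $B$. Let $H'$ be obtained from $H$ by setting to zero the hopping between $B(y,r)$ and its complement. The underlying graph is the same for $H$ and $H'$.

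Put $L_j=1600\cdot4^j$. Each cell $D$ will have a scale $\ell(D)$ and will be either active or inactive. The partition $\mathcal P_0$ consists of $B$ and the singletons outside $B$.

- A singleton $\{v\}$ outside $B$ is *fresh* if $|V_v-E|\ge M/\kappa$. Fresh cells are inactive and have scale $0$.
- The other singletons are *resonant*. They and $B$ are active and have scale $L_0$.

At step $j\ge1$, take all cells of $\mathcal P_{j-1}$ within distance $L_j$ of an active cell. Merge each connected component of this family into a *formed* cell of scale $L_j$, and call the merged cells its *children*. All other cells are retained. This defines $\mathcal P_j$. Cells formed at different steps are regarded as different.

A cell is *special* if it contains $B$ and has scale less than $2r$. In particular, $B$ is special. A formed cell is active if it is special, or if it fails to be quiet for at least one of $H$ and $H'$.

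Thus inactive cells are quiet for both operators, and the active children of $D$ have scale $\ell(D)/4$. No active cell remains once $L_j\ge\max(|\mathbb V|,2r)$. Let $\mathcal P$ be the final partition.

The use of resonant blocks on increasing scales comes from [9, 11]. The growth rule, and the way we charge lengths to it in Lemma 4, are related to the moat-growing method of Goemans and Williamson [10] and the union-find decoder of Delfosse and Nickerson [6].

Let $D$ be a formed cell of scale $L$ which is not quiet, say for $H$. Choose $\eta$ and $f$ violating (3.2), put $u=(H_D-z)^{-1}f$, and let $v_0$ maximize $|u|$ on $\partial D$. Then $|u(v_0)|>\tau$. The child $C_0$ containing $v_0$ is at distance exactly $L$ from the active cells, since otherwise all its neighbours would lie in $D$.

Suppose that $v_i\in\partial C_i$, that the child $C_i$ is inactive, and that $|u(v_i)|>\tau$. Let $m(C_i)$ be the maximum of $|u|$ over the neighbours of $C_i$ in $D\setminus C_i$. On $C_i$ we have
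$$|(H_{C_i}-z)u|\le\max(1,m(C_i))\,e_{C_i}.$$
So (3.2) forces $m(C_i)\ge|u(v_i)|/\tau$. Choose an edge $(v_i',v_{i+1})$ with $v_i'\in C_i$, $v_{i+1}\in D\setminus C_i$ and $|u(v_{i+1})|=m(C_i)$. Let $C_{i+1}$ be the child containing $v_{i+1}$. Then
$$|u(v_i)|\le\tau|u(v_{i+1})|.\tag{3.5}$$

The cells $C_0,\dots,C_{L-1}$ are inactive, because $C_i$ is at distance at least $L-i$ from the active cells. They are distinct, because $m(C_i)$ is strictly increasing. We call the set of oriented edges $(v_i',v_{i+1})$, $0\le i\le L-2$, a *trail* of $D$. Trails arising from $H'$ are defined in the same way. Given the children of $D$, a trail determines the sequence $C_0,\dots,C_{L-1}$.

A trail is *thin* if at least $3L/4$ of these cells are fresh, and *thick* otherwise. A thin trail has at least $L/4$ fresh cells with index $i\ge L/2$. Take every second one among the first $L/4$ of them. List their vertices in order of decreasing index as $w_1,\dots,w_k$, where $k=L/8$.

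Finally, call $D$ *small* if $|D|\le\Delta^{9L}$, and *large* otherwise.

**Lemma 3.** *For a thin trail of a small cell $D$, the vertices $w_j$ lie outside $\partial D$ and (3.3) holds.*

**Proof.** Let $w_j=v_i$. By (3.5), $|u(v_0)|\le\tau^{L/2}|u(w_j)|$, so $w_j\notin\partial D$. By (3.1), $|D|\le\tau^{-L/4}$. The first sum in (3.3) is therefore at most
$$|D|\,(\Delta+|u(v_0)|)\le2\Delta|D|\tau^{-1}|u(v_0)|\le2\Delta\tau|u(w_j)|.$$
If $l>j$, then $w_l=v_{i'}$ with $i'\le i-2$. Since $C_{i'}$ is a singleton,
$$2|A_Du(w_l)|+|u(w_l)|\le3\Delta|u(v_{i'+1})|.$$
By (3.5), the second sum is at most $6\Delta\tau|u(w_j)|$. Finally, $8\Delta\tau<\kappa/3$ by (3.1). $\square$

For $T\subseteq\mathbb V$, define
$$W(T)=\sum_{D:\ D\cap T\neq\emptyset}\ell(D),\qquad\Phi(T)=|T|-16\,W(T),$$
where each cell occurring in the construction is counted once. To *extend $T$ within $D$* means to add vertices of $D$ one at a time, each adjacent to a vertex of $D$ already present. This preserves connectedness. The *cost* of an extension is the increase of $\Phi$.

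**Lemma 4.** *If $T$ meets a cell $D$ and $v\in D$, then $T$ can be extended within $D$ to contain $v$. The cost is at most $4\ell(D)$ if $D$ is not special, and at most $4\ell(D)+2r$ if it is.*

**Proof.** This is trivial for singletons. For $B$, use a path through $o$. Now let $D$ be a formed cell of scale $L$, and assume the statement for its children.

Call two active children *linked* if they are joined by a self-avoiding path of children, of length at most $2L+1$, with no active cell in its interior. The links connect all the active children. Indeed, assign to each child a nearest active child. Adjacent children are then assigned cells at distance at most $2L+1$, and a shortest path between these can be cut into links.

Consequently, there is a walk from a child meeting $T$ to the child containing $v$ which consists of the following paths:

- a shortest path to a nearest active child;
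- a sequence of links through distinct active children;
- a last path, of length at most $L$, containing no active child except its first.

We follow these paths in turn, ignoring the term $2r$ for the moment. Let $(C_0,\dots,C_p)$ be one of them, and suppose that the current set meets $C_0$. If it meets $C_p$, do nothing. Otherwise, let $C_s$ be the last cell of the path that it meets. For $i=s,\dots,p-1$, extend within $C_i$ to a vertex with a neighbour in $C_{i+1}$, and add that neighbour.

Adding the neighbour costs at most $1-16\ell(C_{i+1})$, because $C_{i+1}$ was not met before. So the whole path costs at most
$$p+4\ell(C_s)-16\ell(C_p)\le p+L-16\ell(C_p).$$
If $C_p$ is active, this is at most $3L+1-4L\le0$. For the last path it is at most $2L$. A final extension to $v$ costs at most $L$, giving a total of at most $3L$.

At most one child is special. Such a child is active, and we extend within each active child at most once. So the omitted terms add at most $2r$. If $D$ has a special child but is not itself special, then $2r\le L$, and the total is at most $4L$. $\square$

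Let $S_0\subseteq\mathbb V\setminus B$, and let $S$ be a set of oriented edges. Call $(S_0,S)$ *valid* if every vertex of $S_0$ is resonant and $S$ is a union of thin trails of distinct small cells.

**Lemma 5.** *For any fixed pair, $\mathbb P((S_0,S)\text{ is valid})\le q^{|S_0|+|S|}$.*

**Proof.** Let $\mathcal F_j$ be generated by the set of resonant vertices, the partitions $\mathcal P_0,\dots,\mathcal P_j$, and the potential outside the fresh cells of $\mathcal P_j$. The partition $\mathcal P_{j+1}$ is $\mathcal F_j$-measurable.

Up to this point, the construction has used the potential at a fresh vertex only through the inequality $|V_v-E|\ge M/\kappa$. Given $\mathcal F_j$, these potentials are therefore independent, each with its law conditioned on that inequality. They satisfy the hypothesis of Lemma 2 with $p=2\varepsilon$.

For a formed cell $D$, let $S(D)$ be the set of edges of $S$ joining different children of $D$. These sets are disjoint. Say that $D$ *passes* if it is small and $S(D)$ is a thin trail of $D$.

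Suppose that $D$ is formed at step $j+1$, and condition on $\mathcal F_j$. If $D$ can pass at all, then $S(D)$ determines $w_1,\dots,w_k$. By Lemmas 2 and 3, applied to both $H$ and $H'$, the conditional probability that $D$ passes is at most
$$2\Delta^{9L}\bigl(15\sqrt{2\varepsilon}\bigr)^{L/8}\le q^L\le q^{|S(D)|},\qquad L=\ell(D).$$
For different cells formed at the same step, these events are conditionally independent. Hence
$$\prod_{\substack{D\text{ formed by step }j\\ S(D)\ne\emptyset}}q^{-|S(D)|}\,\mathbf 1\{D\text{ passes}\}$$
is a supermartingale starting from $1$. If the pair is valid, its final value is $q^{-|S|}$. Given $\mathcal F_0$, this has probability at most $q^{|S|}$. The condition on $S_0$ is $\mathcal F_0$-measurable and has probability at most $\varepsilon^{|S_0|}\le q^{|S_0|}$. $\square$

**Proposition 1.** *Let $Y$ be the union of the cells of $\mathcal P$ within distance $\rho$ of the cell of $y$. Then*
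$$\mathbb P\bigl(Y\subseteq B(y,r-1)\bigr)\ge1-2\theta^r.$$

**Proof.** Suppose that some $y'\in Y$ has $d(y,y')\ge r$. We build a connected set $T$ carrying a valid pair of size proportional to $|T|$.

Start from $\{y\}$ and follow a shortest path of cells of $\mathcal P$ to $y'$, using Lemma 4 in each cell. Entering a cell $D$ costs at most $1-16\ell(D)$, and crossing it costs at most $4\ell(D)$. We obtain a connected set $T$ containing $y$ and $y'$, with $\Phi(T)\le\rho+1$.

As long as $T$ meets a non-special formed cell $D$ which has not been processed, process it as follows, writing $L=\ell(D)$.

(i) Extend $T$ within $D$ to meet an active child. If $D$ has a special child, do this by extending to $o$. The cost is at most $4L$.

(ii) If $D$ is active and small, choose a trail of $D$ and add the endpoints of its edges. To do so, extend within $D$ to $v_0'$, add $v_1$, extend within $C_1$ to $v_1'$, and so on. The cells $C_i$ are inactive, hence not special, so the cost is at most $5L+4\sum_i\ell(C_i)$.

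(iii) If $D$ is active and large, then as long as $|T\cap D|<L^2$, extend $T$ within $D$ to a vertex at graph distance at least $8L$ from $T\cap D$. Such a vertex exists because $L^2\Delta^{8L}\le\Delta^{9L}<|D|$. Each extension adds at least $8L$ vertices and costs at most $4L$.

Now let $T$ be the final set, and write $W=W(T)$. Each cell is a child of at most one cell. So (i) and (ii) cost at most $13W$ in total, while (iii) costs at most $|T|/2$. Therefore
$$|T|\le2\rho+2+58W.\tag{3.6}$$

Let $S_0$ be the set of resonant vertices in $T$, and let $S$ be the union of the thin trails chosen in (ii). This pair is valid. Put $s=|S_0|+|S|$ and $\chi=\mathbf 1\{o\in T\}$.

Let $W_{\rm act}$ be the contribution of the active cells to $W$. By (i), $W\le5W_{\rm act}$. We bound $W_{\rm act}$ in four parts.

- If $T$ meets a special cell, it meets the first non-special cell containing $B$, so $\chi=1$ by (i). Special cells thus contribute at most $3r\chi$.
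- Resonant singletons and small cells with a thin chosen trail contribute at most $L_0s$.
- Non-special large active cells of scale $L_j$ are disjoint, and each one that meets $T$ contains at least $L_j^2$ of its vertices. They contribute at most $\sum_{j\ge1}|T|/L_j\le|T|/L_0$.
- A thick chosen trail at scale $L$ passes through more than $L/4$ children of scale at least $L_0$, all of which meet $T$. Cells with such trails contribute at most $4W/L_0$.

Since $L_0=1600$, it follows that
$$W\le30r\chi+10L_0s+10|T|/L_0.$$
Together with (3.6), this gives
$$|T|\le r/2+3480r\chi+2\cdot10^6s.$$
We always have $|T|\ge r$, and $|T|\ge7000r$ if $\chi=1$. In both cases, the first two terms sum to at most $|T|/2$. Hence $s\ge c|T|$.

There are at most $\Delta^{2t}$ connected sets of size $t$ containing $y$. Each carries at most $2^{(\Delta+1)t}$ pairs $(S_0,S)$. By Lemma 5, the probability that $y'$ exists is at most
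$$\sum_{t\ge r}\Delta^{2t}2^{(\Delta+1)t}q^{ct}=\sum_{t\ge r}\theta^t\le2\theta^r.\qquad\square$$

## 4. Proofs of the main theorems

As in von Dreifus and Klein [8], we test one region at the eigenvalues of an independent region. Since there is no Wegner estimate, we compare the distances from an energy to the two local spectra, however small these distances are.

Let the graph be finite. Write $P_\lambda$ for the eigenprojection of $H$ at $\lambda$, and $\mathcal Z_y$ for the spectrum of $H_{B(y,r)}$. Put $n=\Delta^{r+1}$, which bounds the size of every ball of radius $r$.

Say that $y$ is *$E$-good* if there is a partition into cells quiet at $E$ for both $H$ and $H'$ such that the union $Y$ of the cells within distance $\rho$ of the cell of $y$ lies in $B(y,r-1)$.

**Lemma 6.** *There is an absolute constant $\beta>0$ such that, if $y$ is $E$-good, then*

(a) *$P_E\delta_y$ is supported in $B(y,r)$;*

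(b) *the set $\Lambda_y(E)=\{\lambda\in\mathbb R:0<|\lambda-E|\le\operatorname{dist}(\lambda,\mathcal Z_y)\}$ satisfies*
$$\mu_y(\Lambda_y(E))\le3000\,\Delta^2n^4\tau^{\beta\rho}.$$

**Proof.** Let $U$ be the set of endpoints of edges joining $Y$ to its complement. Then $U\subseteq B(y,r)$. Each vertex of $U$ is a boundary vertex of a cell at distance at least $\rho$ from the cell of $y$. The commutator $[H,\mathbf 1_Y]$ has non-zero entries only in $U\times U$.

(a) By Lemma 1(a), $\mu_w(\{E\})=0$ for $w\in U$. So $\psi=P_E\delta_y$ vanishes on $U$, and hence $\mathbf 1_{Y^c}\psi\in\ker(H-E)$. It follows that
$$\|\mathbf 1_{Y^c}\psi\|^2=\langle\mathbf 1_{Y^c}\psi,P_E\delta_y\rangle=\langle\mathbf 1_{Y^c}\psi,\delta_y\rangle=0.$$

(b) For $\zeta\notin\mathcal Z_y$, let $g_\zeta=(H_{B(y,r)}-\zeta)^{-1}\delta_y$, extended by zero. For $\lambda\in\Lambda_y(E)$ we have
$$(H-\lambda)\mathbf 1_Yg_\lambda=\delta_y+[H,\mathbf 1_Y]g_\lambda.$$
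Applying $P_\lambda$ and the Cauchy–Schwarz inequality, we obtain
$$\mu_y(\{\lambda\})\le n\Delta^2\max_{v\in U}|g_\lambda(v)|^2\sum_{w\in U}\mu_w(\{\lambda\}).\tag{4.1}$$

Fix $v\in U$ and put $\sigma=|\lambda-E|$. Let $(\lambda_m,\varphi_m)$ be a complete orthonormal system of eigenpairs of $H_{B(y,r)}$, and put $s_m=|\lambda_m-E|$. Lemma 1(a), applied to $H'$, gives $|\varphi_m(v)|^2\le2s_m$. Consider the domain
$$\Omega=\{|\zeta-\lambda|<\sigma/2\}\cup\{|\operatorname{Re}\zeta-E|<2\sigma,\ \sigma/4<\operatorname{Im}\zeta<3\sigma\}.$$
For $\zeta\in\Omega$ we have $|\zeta-\lambda_m|\ge\sigma/4$ and $|\zeta-E|\le4\sigma$. Thus $\sigma+s_m\le21|\zeta-\lambda_m|$, and the eigenfunction expansion gives
$$|g_\zeta(v)|\le30\sum_m\frac{\sqrt{s_m}}{\sigma+s_m}\le\frac{15n}{\sqrt\sigma},\qquad\zeta\in\Omega.\tag{4.2}$$

On the segment $E+i[\sigma,2\sigma]$, Lemma 1(b) applied to $H'$ gives $|g_\zeta(v)|\le\tau^\rho/\sqrt\sigma$. Let $\beta>0$ be the harmonic measure of this segment, seen from $\lambda$, in $\Omega$ with the segment removed. By translation, scaling and reflection, $\beta$ is an absolute constant. Since $\log|g_\zeta(v)|$ is subharmonic in $\Omega$,
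$$|g_\lambda(v)|\le15n\,\tau^{\beta\rho}/\sqrt\sigma.$$
Multiplying this by the first bound in (4.2), we find
$$|g_\lambda(v)|^2\le450n\,\tau^{\beta\rho}F(\sigma),\qquad F(\sigma)=\sum_m\frac{\sqrt{s_m}}{\sqrt\sigma\,(\sigma+s_m)}.$$

The function $F$ is non-increasing and $\int_0^\infty F\le\pi n$. So Lemma 1(a), applied to $H$, yields
$$\int_{\lambda\neq E}F(|\lambda-E|)\,d\mu_w(\lambda)\le2\pi n\qquad\forall w\in U.$$
Summing (4.1) over $\lambda$ proves the claim, as $900\pi<3000$. $\square$

**Proof of Theorem 1.** First let the graph be finite, and let $J\subset I$ be a compact interval. Put $\rho=\lfloor d(x,y)/112000\rfloor$ and $r=16\rho$, so that $d(x,y)\ge7000r$. Since $Q_I\le1$, we may assume that $\rho\ge100$.

Replace each point of $\mathcal Z_x$ by the nearest point of $J$, and call the resulting set $\mathcal E_x$. It has at most $n$ elements and is determined by the potential on $B(x,r)$. Moreover,
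$$\operatorname{dist}(\lambda,\mathcal E_x)\le\operatorname{dist}(\lambda,\mathcal Z_x)\qquad\forall\lambda\in J.$$
Define $\mathcal E_y$ in the same way.

Condition on the potential in $B(x,r)$ and apply Proposition 1 with $o=x$. Then do the same with $x$ and $y$ exchanged. With probability at least $1-4n\theta^r$, the vertex $y$ is $E$-good for all $E\in\mathcal E_x$, and $x$ is $E$-good for all $E\in\mathcal E_y$. Assume that this event occurs.

Every $\lambda\in J$ satisfies $\operatorname{dist}(\lambda,\mathcal Z_x)\le\operatorname{dist}(\lambda,\mathcal Z_y)$ or the reverse inequality. Hence
$$J\subseteq\mathcal E_x\cup\mathcal E_y\cup\Lambda\cup\Lambda',\qquad\Lambda=\bigcup_{E\in\mathcal E_x}\Lambda_y(E),\quad\Lambda'=\bigcup_{E\in\mathcal E_y}\Lambda_x(E).$$
By Lemma 6(a), $P_\lambda(x,y)=0$ for $\lambda\in\mathcal E_x\cup\mathcal E_y$. By the Cauchy–Schwarz inequality and Lemma 6(b),
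$$Q_J(x,y)=\sum_{\lambda\in J}|P_\lambda(x,y)|\le\mu_y(\Lambda)^{1/2}+\mu_x(\Lambda')^{1/2}\le110\,\Delta n^3\tau^{\beta\rho/2}.$$
Since $\tau\le\Delta/M$, we conclude that
$$\mathbb E\,Q_J(x,y)\le4\Delta(\Delta\theta)^{16\rho}+110\,\Delta^4\bigl(\Delta^{48}(\Delta/M)^{\beta/2}\bigr)^\rho.$$
Choose $\varepsilon$ small and $M$ large enough that, in addition to the requirements of Section 3,
$$\Delta\theta\le e^{-7000a},\qquad\Delta^{48}(\Delta/M)^{\beta/2}\le e^{-112000a}.$$
Letting $J$ increase to $I$ proves the theorem for finite graphs, with constants depending only on $\Delta$ and $a$.

For an infinite graph, apply this result to the subgraphs induced on $B(x,k)$, and denote their correlators by $Q_I^{(k)}$. The operators $A_{B(x,k)}$, extended by zero, are uniformly bounded and converge strongly to $A$. Hence $A_{B(x,k)}+V\to H$ in the strong resolvent sense.

Since $I$ is open, the supremum defining $Q_I$ may be restricted to continuous functions with compact support in $I$. Therefore $Q_I(x,y)\le\liminf_kQ_I^{(k)}(x,y)$, and Fatou's lemma completes the proof. $\square$

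**Proof of Theorem 2.** (a) At most $\Delta^k$ vertices are at distance $k$ from $x$. By Theorem 1,
$$\mathbb E\sum_ye^{b\,d(x,y)}Q_I(x,y)\le C\sum_{k\ge0}e^{-k},\tag{4.3}$$
which implies the claim.

(b) Almost surely, the sum in (4.3) is finite for every $x$. The orbit $\{e^{-itH}\mathbf 1_I(H)\delta_x\}_{t\in\mathbb R}$ is then dominated pointwise by the square-summable function $Q_I(x,\cdot)$, so it is precompact. By the RAGE theorem (see [2, 12]), a vector with a precompact orbit lies in the closed span of the eigenvectors. Thus the spectrum in $I$ is pure point.

For an eigenvalue $\lambda\in I$, the vectors $P_\lambda\delta_x$ span a dense subspace of the eigenspace, and $|P_\lambda\delta_x|\le Q_I(x,\cdot)$. The Gram–Schmidt procedure gives the required basis. $\square$

## 5. Applications

In this section we fix $b>0$, and $a$, $\varepsilon$, $M$ are as in Theorem 2. We say that an operator is *localized* in $I$ if the conclusions of both theorems hold. We consider
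$$H_\gamma=\gamma A+V,\qquad\gamma>0,$$
where the $V_x$ are i.i.d. with law $\nu$, and apply the theorems to $H_\gamma/\gamma$.

### 5.1. Large disorder and extreme energies

**Proposition 2.** *Suppose that every atom of $\nu$ has mass less than $\varepsilon$. Then the following hold on every connected graph of degree at most $\Delta$.*

(a) *For all sufficiently small $\gamma$, the operator $H_\gamma$ is localized in $\mathbb R$.*

(b) *For every $\gamma>0$ there is an $E_0$ such that $H_\gamma$ is localized in $(E_0,\infty)$ and in $(-\infty,-E_0)$.*

*In particular, both statements hold for every non-atomic law.*

**Proof.** As $\delta\downarrow0$, the quantity $\sup_t\nu([t-\delta,t+\delta])$ decreases to the largest mass of an atom. Choose $\delta$ for which it is at most $\varepsilon$.

(a) If $\gamma\le\delta/M$, then $V/\gamma$ satisfies (2.1) with $\kappa=1$ and $I=\mathbb R$.

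(b) Take $\kappa=\min(1,\delta/\gamma)$, and choose $E_0$ so that $\mathbb P(|V_x|>E_0-\gamma M/\kappa)\le\varepsilon$. $\square$

Part (b) is of interest when $\nu$ has unbounded support.

Some bound on the atoms is needed to obtain a prescribed rate $a$. Suppose that $\nu$ has an atom of mass $p$, and take the adjacency matrix of a path of length $d$ with endpoints $x,y$. With probability at least $p^{d+1}$ the potential is constant, and then reflection symmetry gives $Q_{\mathbb R}(x,y)=1$ for every $\gamma$. So a bound $Ce^{-ad}$ valid on all graphs forces $p\le e^{-a}$.

### 5.2. Potentials with finitely many values

Let $\nu$ be uniform on $\{0,\frac1{N-1},\dots,1\}$, as in [11].

**Proposition 3.** *If $N\ge2/\varepsilon$ and $\gamma\le\varepsilon/(4M)$, then $H_\gamma$ is localized in $\mathbb R$ on every connected graph of degree at most $\Delta$.*

**Proof.** A closed interval of length $2M\gamma$ has $\nu$-measure at most $2M\gamma+1/N\le\varepsilon$. So $V/\gamma$ satisfies (2.1) with $\kappa=1$ and $I=\mathbb R$. $\square$

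On $\mathbb Z^d$, this replaces the condition $\gamma\le(N-1)^{-20}$ of [11] by one independent of $N$. It also improves the decay of the mean correlator from a power law to an exponential. The same statement covers the kagome lattice, hyperbolic tilings and all Cayley graphs of finitely generated groups. We do not address the level-spacing estimates of [11].

### 5.3. Random graphs and magnetic fields

The constants in Theorem 1 depend on the graph and on $A$ only through $\Delta$. By conditioning, Propositions 2 and 3 therefore remain true for any random hopping matrix independent of $V$. This includes arbitrary magnetic phases and arbitrary bond percolation, with any dependence between edges. In the same way, they hold for almost every realization of a random connected graph of degree at most $\Delta$ that is independent of the potential, with constants that do not depend on the number of vertices.
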